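# The relation $\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$ is a theorem of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Hajnal asked whether $\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$ can be proved without GCH. We prove it in ZFC. More generally, we prove $\lambda^+\nrightarrow(\lambda^+,(3)_{\operatorname{cf}\lambda})^2$, in a stronger bipartite form, for every singular $\lambda$ that is not a fixed point of the aleph function, and for every singular $\lambda$ with $\operatorname{pp}(\lambda)=\lambda^+$.

## 1. Introduction

For infinite cardinals $\chi,\kappa$, the relation $\chi\nrightarrow(\chi,(3)_\kappa)^2$ says that some colouring $[\chi]^2\to\kappa$ has no $0$-homogeneous set of size $\chi$ and no monochromatic triangle of a nonzero colour. We study the relation

$$\lambda^+\nrightarrow(\lambda^+,(3)_{\operatorname{cf}\lambda})^2 \tag{$\ast_\lambda$}$$

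for singular $\lambda$.

### Previous results

The relation goes back to Erdős, Hajnal and Rado [EHR]. It holds if $2^\lambda=\lambda^+$ [EHMR, Theorem 20.2]. It also holds if $2^{\operatorname{cf}\lambda}>\lambda$, because $2^\kappa\nrightarrow(3)^2_\kappa$. Problem 5 of the Erdős–Hajnal list [EH] asks whether $(\ast_{\aleph_\omega})$ can be proved without GCH.

The best previous results that we know of are due to Garti, Hayut and Shelah [GHS]. They proved that $(\ast_\lambda)$ is *consistent* with $\lambda$ being a strong limit and $2^\lambda>\lambda^+$. They obtained this at $\aleph_{\omega^2}$ from a strong cardinal, and at $\aleph_\omega$ from a supercompact cardinal. They also derived $(\ast_\lambda)$ from a stick principle. They left the ZFC question open, expressed the belief that the positive relation is consistent, and asked whether it can be forced at $\aleph_\omega$ [GHS, Question 2.4].

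### New results

Let $\mathrm T(\chi,\kappa)$ be the following statement.

> There is a family of at most $\kappa$ triangle-free graphs on $\chi$ such that, for all $A,B\in[\chi]^\chi$, some graph in the family has an edge with one end in $A$ and the other in $B$.

This implies $\chi\nrightarrow(\chi,(3)_\kappa)^2$. Indeed, index the graphs by nonzero ordinals below $\kappa$. Colour a pair by the least index of a graph containing it, and by $0$ if there is none. Then take $A=B$.

Recall that $\operatorname{pp}(\lambda)$ is the supremum of the cofinalities of the ultraproducts $\prod\mathfrak a/D$, where $\mathfrak a\subseteq\lambda$ is a cofinal set of $\operatorname{cf}\lambda$ regular cardinals and the ultrafilter $D$ contains no bounded set. We have $\lambda^+\le\operatorname{pp}(\lambda)\le\lambda^{\operatorname{cf}\lambda}\le2^\lambda$.

**Theorem 1 (ZFC).** *Let $\lambda$ be singular. If $\lambda<\aleph_\lambda$ or $\operatorname{pp}(\lambda)=\lambda^+$, then $\mathrm T(\lambda^+,\operatorname{cf}\lambda)$ holds, and hence so does $(\ast_\lambda)$. In particular,*
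$$\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2 .$$

This solves the problem of Erdős and Hajnal, and shows that the positive relation cannot be forced at $\aleph_\omega$. We derive it from the following theorem.

**Theorem 2.** *Let $\lambda$ be singular and $\kappa=\operatorname{cf}\lambda$. Let $\langle\theta_i:i<\kappa\rangle$ be a strictly increasing sequence of regular cardinals with supremum $\lambda$, and let $D$ be an ultrafilter on $\kappa$ containing no bounded set. If*
$$\operatorname{cf}\Big(\prod_{i<\kappa}\theta_i^+/D\Big)=\lambda^+,$$
*then $\mathrm T(\lambda^+,\kappa)$ holds.*

The proof of Theorem 2 occupies Sections 2–5. It uses only Fodor's lemma and Ulam's theorem on splitting stationary sets. Section 6 deduces Theorem 1 using standard pcf theory. Section 7 gives consequences and states what remains open.

### Method

As in [GHS], we build triangle-free graphs at cardinals below $\lambda$ and pull them back to $\lambda^+$. Their construction at $\aleph_\omega$ uses forcing to ensure that large subsets of $\lambda^+$ have positive projections.

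Here a vertex at level $\theta^+$ carries a small *set* of ordinals. We need only one member of this set to lie in a suitable club or stationary set, and we need not know which member it is. That much guessing is available in ZFC. The main work is to design triangle-free graphs for which it suffices (Lemmas 5 and 6).

Several ingredients are borrowed. Lemma 3 is a standard property of Todorcevic's walks [T]. Lemma 8 adapts Shelah's club-guessing argument [Sh, Chapter III]; compare [ES]. Avoiding triangles by controlling lower neighbourhoods is a device familiar from [HM] and [EHMR].

## 2. Tools at the successor of a regular cardinal

In Sections 2 and 3, fix an uncountable regular cardinal $\theta$, and put
$$\mu=\theta^+,\qquad S=\{\varepsilon<\mu:\operatorname{cf}\varepsilon=\theta\}.$$
A subset of $\mu$ is *small* if it has size less than $\theta$. If $a$ is small and $\varepsilon\in S$, then $a\cap\varepsilon$ is bounded in $\varepsilon$.

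Fix the following objects.

- For each nonzero limit $\eta<\mu$, a club $C_\eta\subseteq\eta$ of order type $\operatorname{cf}\eta$. Put $C_{\eta+1}=\{\eta\}$ and $C_0=\varnothing$.
- For $0<\eta<\mu$, a surjection $g_\eta:\theta\to\eta$.
- A function $\pi:\mu\to\theta$ such that $S_t=S\cap\pi^{-1}\{t\}$ is stationary for every $t<\theta$.
- An injection $p:\theta\times\theta\to\theta$.

### Separation

For $\varepsilon\in S$ and $k<\theta$, let $C_\varepsilon(k)$ be the $k$-th element of $C_\varepsilon$, and let
$$I(\varepsilon,k)=\{\xi:C_\varepsilon(k)<\xi<\varepsilon\}.$$
Say that $k$ *separates* a small set $a$ if $a\cap I(\varepsilon,k)=\varnothing$ for all $\varepsilon\in a\cap S$.

Since $\theta$ is regular, every small set is separated by some $k<\theta$. If $k$ separates $a$, then so does every larger $k'<\theta$. Moreover, the intervals $I(\varepsilon,k)$ for $\varepsilon\in a\cap S$ are then pairwise disjoint, since $\varepsilon'<\varepsilon$ in $a\cap S$ implies $\varepsilon'\le C_\varepsilon(k)$.

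### Covering initial segments

For $\varepsilon\in S$, let
$$\mathcal R_\varepsilon=\{g_\eta[j]:0<\eta<\varepsilon,\ j<\theta\}.$$
This is a family of at most $\theta$ small sets. Pressing down on $\eta$ and then fixing $j$ gives:

> **(R)** If $W\subseteq S$ is stationary and $r_\varepsilon\in\mathcal R_\varepsilon$ for $\varepsilon\in W$, then $r_\varepsilon$ is constant on a stationary subset of $W$.

For small $a$ and $\varepsilon\in S$, choose $r(a,\varepsilon)\in\mathcal R_\varepsilon$ containing $a\cap\varepsilon$. This is possible because $a\cap\varepsilon$ is bounded in $\varepsilon$ and $\theta$ is regular. Put
$$a^*=a\cup\bigcup_{\varepsilon\in a\cap S}r(a,\varepsilon).$$
Then $a^*$ is small.

### Walks

For $\xi\le\eta<\mu$, put $\operatorname{tr}_0(\xi,\eta)=\eta$ and
$$\operatorname{tr}_{l+1}(\xi,\eta)=\begin{cases}\min\big(C_{\operatorname{tr}_l(\xi,\eta)}\setminus\xi\big)&\text{if }\operatorname{tr}_l(\xi,\eta)>\xi,\\ \xi&\text{otherwise.}\end{cases}$$
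For $l<\omega$, let $c_l(\xi,\eta)=\pi(\operatorname{tr}_l(\xi,\eta))$.

**Lemma 3.** *If $\delta\in S_t$ and $\delta\le\eta<\mu$, then there are $l<\omega$ and $\zeta<\delta$ such that $c_l(\xi,\eta)=t$ whenever $\zeta<\xi<\delta$.*

*Proof.* Put $\eta_j=\operatorname{tr}_j(\delta,\eta)$, and let $l$ be least with $\eta_l=\delta$. For $j<l$, the set $C_{\eta_j}\cap\delta$ is a proper initial segment of $C_{\eta_j}$. It is therefore small, and so bounded in $\delta$. Let $\zeta<\delta$ bound these finitely many sets. If $\zeta<\xi<\delta$, then $\min(C_{\eta_j}\setminus\xi)=\eta_{j+1}$ for all $j<l$. Hence $\operatorname{tr}_l(\xi,\eta)=\delta$. ∎

## 3. Two constructions of triangle-free graphs

Let $V$ be the set of quadruples $x=(t_x,k_x,a_x,\xi_x)$ such that:

- $t_x,k_x<\theta$ and $\xi_x<\mu$;
- $a_x$ is a small subset of $\xi_x$;
- $k_x$ separates $a_x$.

Let $R$ be a binary relation on $V$ such that $x\mathrel Ry$ implies $\xi_x<\xi_y$. Define a graph $G(R)$ on $V$. Its edges are the pairs $\{x,y\}$ such that $x\mathrel Ry$ and no $z\in V$ satisfies both $z\mathrel Rx$ and $z\mathrel Ry$.

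**Lemma 4.** *$G(R)$ is triangle-free.*

*Proof.* The vertices of a triangle could be named so that $\xi_z<\xi_x<\xi_y$. Then $z\mathrel Rx$ and $z\mathrel Ry$, so $\{x,y\}$ is not an edge. ∎

For $\varepsilon\in S$, call $(x,y)\in V\times V$ an **$\varepsilon$-pair** if
$$t_x\ne t_y,\qquad k_x\ge k_y,\qquad \varepsilon\in a_y,\qquad a_y^*\subseteq a_x .$$
Every $\varepsilon$-pair satisfies
$$\varepsilon\in a_x\qquad\text{and}\qquad a_y\cap\varepsilon\subseteq r(a_y,\varepsilon)\subseteq a_x. \tag{1}$$

The next two lemmas turn a sufficient supply of $\varepsilon$-pairs into an edge.

### The first graph

Write $x\mathrel Py$ if $\xi_x<\xi_y$, $t_x\ne t_y$, $k_x\ge k_y$, and there is $\varepsilon\in a_y\cap S$ such that
$$\xi_x\in I(\varepsilon,k_x)\qquad\text{and}\qquad\pi(\varepsilon)=p(t_x,t_y).$$

**Lemma 5.** *Let $X,Y\subseteq V$. Suppose that for stationarily many $\varepsilon\in S$ there is an $\varepsilon$-pair $(x,y)\in X\times Y$ with $\pi(\varepsilon)=p(t_x,t_y)$. Then $G(P)$ has an edge between $X$ and $Y$.*

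*Proof.* Choose such a pair $(x_\varepsilon,y_\varepsilon)$ for each of these $\varepsilon$. By Fodor's lemma and (R), there is a stationary set $W$ on which all of
$$t_{x_\varepsilon},\quad t_{y_\varepsilon},\quad k_{x_\varepsilon},\quad k_{y_\varepsilon},\quad r(a_{y_\varepsilon},\varepsilon),\quad C_\varepsilon(k_{x_\varepsilon})$$
are constant. Call the last two constant values $r$ and $\eta$.

Take $\bar\varepsilon\in W$ and put $x=x_{\bar\varepsilon}$. Then take $\varepsilon\in W$ above $\xi_x$ and put $y=y_\varepsilon$. We have
$$\eta<\bar\varepsilon<\xi_x<\varepsilon<\xi_y,$$
so $\varepsilon$ witnesses $x\mathrel Py$. By (1), $a_y\cap\varepsilon\subseteq r\subseteq a_x$.

Suppose that $z\mathrel Px$, witnessed by $\varepsilon'\in a_x$, and $z\mathrel Py$, witnessed by $\varepsilon''\in a_y$. Since $k_z\ge k_x\ge k_y$, the ordinal $k_z$ separates both $a_x$ and $a_y$. There are three cases.

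- *$\varepsilon''>\varepsilon$.* Then $C_{\varepsilon''}(k_z)<\xi_z<\xi_x<\varepsilon<\varepsilon''$. Thus $\varepsilon\in a_y\cap I(\varepsilon'',k_z)$, contradicting separation.
- *$\varepsilon''=\varepsilon$.* Then $p(t_z,t_y)=\pi(\varepsilon)=p(t_x,t_y)$. Thus $t_z=t_x$, contradicting $z\mathrel Px$.
- *$\varepsilon''<\varepsilon$.* Then $\varepsilon'$ and $\varepsilon''$ both lie in $a_x\cap S$, and $\xi_z\in I(\varepsilon',k_z)\cap I(\varepsilon'',k_z)$. Separation gives $\varepsilon'=\varepsilon''$. Thus $p(t_z,t_x)=p(t_z,t_y)$, contradicting $t_x\ne t_y$.

So there is no such $z$, and $\{x,y\}$ is an edge of $G(P)$. ∎

### The second family of graphs

Lemma 5 requires control over $\pi(\varepsilon)$. The next construction does without this, but requires $k_x=k_y$.

For $l,m<\omega$, write $y\mathrel{Q_{l,m}}x$ if the following hold:

- **(Q1)** $\xi_y<\xi_x$ and $t_y\neq t_x$.
- **(Q2)** $c_l(\xi_y,\xi_x)=t_y$.
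- **(Q3)** $\{c_m(q,\varepsilon):\varepsilon\in a_y\cap S,\ q\in a_x\cap I(\varepsilon,k_y)\}=\{t_x\}$.

Thus (Q3) says that at least one such pair $(q,\varepsilon)$ exists, and that every such pair has colour $t_x$.

**Lemma 6.** *Let $X,Y\subseteq V$. Suppose that for every club $E\subseteq\mu$ there are $\varepsilon\in E\cap S$ and an $\varepsilon$-pair $(x,y)\in X\times Y$ such that $k_x=k_y$ and $E\cap(\varepsilon,\xi_x)\ne\varnothing$. Then some $G(Q_{l,m})$ has an edge between $X$ and $Y$.*

*Proof.* **Step 1: fixing the parameters.** Let $\Pi_\varepsilon$ be the set of $\varepsilon$-pairs $(x,y)\in X\times Y$ with $k_x=k_y$. Let $W_0$ be the set of $\varepsilon\in S$ for which $\{\xi_x:(x,y)\in\Pi_\varepsilon\}$ is unbounded in $\mu$.

The set $W_0$ is stationary. To see this, let $b(\varepsilon)<\mu$ bound $\{\xi_x:(x,y)\in\Pi_\varepsilon\}$ for each $\varepsilon\in S\setminus W_0$. A club that is disjoint from $W_0$ and consists of closure points of $b$ would contradict the hypothesis.

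For fixed $\varepsilon\in W_0$, the tuple $(t_x,t_y,k_x,r(a_y,\varepsilon))$ takes at most $\theta$ values on $\Pi_\varepsilon$. Choose a value that is attained with arbitrarily large $\xi_x$. By Fodor's lemma and (R), there is a stationary $W\subseteq W_0$ on which this value is a constant $(s,t,k,r)$ and $C_\varepsilon(k)$ is a constant $\eta$.

Then $s\ne t$, and (1) gives the following for every $\varepsilon\in W$.

- **(i)** There is $y\in Y$ with $t_y=t$, $k_y=k$, $\varepsilon\in a_y$ and $a_y\cap\varepsilon\subseteq r$.
- **(ii)** There are $x\in X$, with $\xi_x$ arbitrarily large, such that $t_x=s$, $k_x=k$ and $r\cup\{\varepsilon\}\subseteq a_x$.

**Step 2: pressing down again.** Fix $\varepsilon\in W$. For each $\delta\in S_t$ above $\varepsilon$, choose $x=x_{\varepsilon,\delta}$ as in (ii) with $\xi_x\ge\delta$. By Lemma 3 and the smallness of $a_x$, there are $l<\omega$ and $\zeta<\delta$ such that
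$$a_x\cap\delta\subseteq\zeta,\qquad\text{and}\qquad c_l(\xi,\xi_x)=t\ \text{ for all }\xi\in(\zeta,\delta). \tag{2}$$
By Fodor's lemma, a single pair $(l_\varepsilon,\zeta_\varepsilon)$ works for unboundedly many $\delta$. Since $\varepsilon\in a_x\cap\delta$, we have $\varepsilon<\zeta_\varepsilon$.

**Step 3: choosing the two vertices.** Make the following choices in order.

1. Choose a limit point $\delta'$ of $W$ such that $\delta'\in S_s$ and $\zeta_\varepsilon<\delta'$ for all $\varepsilon\in W\cap\delta'$.
2. Choose $\varepsilon\in W$ above $\delta'$, and choose $y$ as in (i) for this $\varepsilon$.
3. By Lemma 3, choose $m<\omega$ and $\zeta'<\delta'$ such that $c_m(q,\varepsilon)=s$ for all $q\in(\zeta',\delta')$.
4. Choose $\bar\varepsilon\in W\cap(\zeta',\delta')$. Put $l=l_{\bar\varepsilon}$ and $\zeta=\zeta_{\bar\varepsilon}$.
5. Choose $\delta\in S_t$ above $\xi_y$ such that $x=x_{\bar\varepsilon,\delta}$ satisfies (2) with these $l$ and $\zeta$.

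We have
$$\max(\eta,\zeta')<\bar\varepsilon<\zeta<\delta'<\varepsilon<\xi_y<\delta\le\xi_x .$$
Moreover:

- **(a)** $a_y\cap\varepsilon\subseteq a_x$.
- **(b)** $\bar\varepsilon\in a_x\cap(\eta,\delta)\subseteq[\bar\varepsilon,\zeta)$.
- **(c)** $c_m(q,\varepsilon)=s$ for all $q\in[\bar\varepsilon,\zeta)$.
- **(d)** $c_l(\xi,\xi_x)=t$ for all $\xi\in[\varepsilon,\xi_y]$.

Here (a) follows from (i) and (ii), (c) from the choice of $m$, and (d) from (2). For (b), use (2) together with the fact that $a_x$ misses $I(\bar\varepsilon,k)=(\eta,\bar\varepsilon)$, because $k$ separates $a_x$.

**Step 4: $y\mathrel{Q_{l,m}}x$.** Condition (Q1) is clear, and (Q2) follows from (d). For (Q3), let $\varepsilon'\in a_y\cap S$.

- If $\varepsilon'<\varepsilon$, then $\varepsilon'\in a_x$ by (a). So $a_x\cap I(\varepsilon',k)=\varnothing$ by separation.
- If $\varepsilon'>\varepsilon$, then $I(\varepsilon',k)\subseteq(\varepsilon,\xi_y)$, since $k$ separates $a_y$. So $a_x\cap I(\varepsilon',k)=\varnothing$ by (b).
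- If $\varepsilon'=\varepsilon$, then $I(\varepsilon',k)=(\eta,\varepsilon)$. By (b), this interval meets $a_x$ in a nonempty subset of $[\bar\varepsilon,\zeta)$. By (c), every $q$ in this subset has $c_m(q,\varepsilon)=s=t_x$.

This proves (Q3).

**Step 5: there is no common predecessor.** Suppose that $z\mathrel{Q_{l,m}}y$ and $z\mathrel{Q_{l,m}}x$. By (Q3) for $(z,y)$, there are $\varepsilon'\in a_z\cap S$ and $q\in a_y\cap I(\varepsilon',k_z)$ with $c_m(q,\varepsilon')=t$.

If $q\in a_x$, then (Q3) for $(z,x)$ gives $c_m(q,\varepsilon')=s$, which is impossible. So $q\notin a_x$, and (a) gives $q\ge\varepsilon$. Therefore
$$\varepsilon\le q<\varepsilon'<\xi_z<\xi_y .$$
By (d), $c_l(\xi_z,\xi_x)=t=t_y$. By (Q2) for $(z,x)$, $c_l(\xi_z,\xi_x)=t_z$. Thus $t_z=t_y$, contradicting (Q1) for $(z,y)$.

Hence $\{x,y\}$ is an edge of $G(Q_{l,m})$. ∎

## 4. Slaloms

Let $\lambda$, $\kappa$, $\langle\theta_i:i<\kappa\rangle$ and $D$ be as in Theorem 2. Discarding an initial segment, we may assume that $\theta_0>\kappa$. Put $\mu_i=\theta_i^+$.

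Carry out Sections 2 and 3 for each $\theta_i$. A superscript $i$, as in $S^i$, $V^i$ or $P^i$, indicates the level. "For almost all $i$" means "for all $i$ in some member of $D$".

A *slalom* is a function $w$ on $\kappa$ with $w(i)\in[\mu_i]^{<\theta_i}$ for every $i$.

**Lemma 7.** *Given at most $\lambda$ slaloms, there is a slalom $w$ such that each given slalom $u$ satisfies $u(i)\subseteq w(i)$ for almost all $i$. Also, every subset of $\prod_i\theta_i/D$ or of $\prod_i\mu_i/D$ of size at most $\lambda$ has a strict upper bound.*

*Proof.* Put $\sigma_i=\sup_{j<i}\theta_j$. Then $\sigma_i<\theta_i$, since $\theta_i>\kappa$ is regular, and the $\sigma_i$ converge to $\lambda$. Given slaloms $u_\gamma$ for $\gamma<\lambda$, put $w(i)=\bigcup_{\gamma<\sigma_i}u_\gamma(i)$. Given functions $e_\gamma$ for $\gamma<\lambda$, put $e(i)=\sup_{\gamma<\sigma_i}(e_\gamma(i)+1)$. ∎

Lemma 7 does not use the cofinality hypothesis of Theorem 2. We now use that hypothesis to fix a sequence $\langle f_\alpha:\alpha<\lambda^+\rangle$ that is increasing and cofinal in $\prod_i\mu_i/D$.

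**Lemma 8.** *There is a family $\mathcal W$ of at most $\lambda^+$ slaloms with the following property. For every sequence of clubs $E_i\subseteq\mu_i$ $(i<\kappa)$, some $w\in\mathcal W$ satisfies*
$$w(i)\cap E_i\cap S^i\ne\varnothing\quad\text{for almost all }i.$$

*Proof.* Call $a\subseteq\mu_i$ *full* if $C^i_\eta\subseteq a$ for all $\eta\in a\setminus S^i$. Every small set is contained in a small full set. Indeed, $C^i_\eta$ is small for $\eta\notin S^i$, so we can close off in $\omega$ steps.

Suppose that the lemma fails. By recursion on $\nu<\kappa^+$, we choose slaloms $w^\nu_\alpha$ for $\alpha<\lambda^+$, and clubs $E^\nu_i\subseteq\mu_i$ for $i<\kappa$.

At stage $\nu$, let $w^\nu_\alpha(i)$ be a small full set that has $f_\alpha(i)$ as an element and includes
$$w^{\nu'}_\alpha(i)\cup\{\sup(E^{\nu'}_i\cap\eta):\eta\in w^{\nu'}_\alpha(i)\}$$
for every $\nu'<\nu$. This is possible since $|\nu|\le\kappa<\theta_i$. The family $\{w^\nu_\alpha:\alpha<\lambda^+\}$ does not satisfy the lemma, and $D$ is an ultrafilter. So we can choose clubs $E^\nu_i$ such that, for every $\alpha<\lambda^+$,
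$$w^\nu_\alpha(i)\cap E^\nu_i\cap S^i=\varnothing\quad\text{for almost all }i. \tag{3}$$

Put $E_i=\bigcap_{\nu<\kappa^+}E^\nu_i$. This is a club, as $\kappa^+<\mu_i$. Since the $f_\alpha$ are cofinal, we can fix $\alpha$ such that
$$|E_i\cap f_\alpha(i)|=\theta_i\quad\text{for almost all }i. \tag{4}$$

For each $\nu<\kappa^+$, some $i<\kappa$ satisfies the equalities in both (3) and (4). Hence a single $i$ does so for infinitely many stages $\nu_0<\nu_1<\cdots$. Fix this $i$ and put $u_n=w^{\nu_n}_\alpha(i)$. The set $\bigcup_nu_n$ is small, so there is
$$\gamma\in\big(E_i\cap f_\alpha(i)\big)\setminus\bigcup_nu_n .$$

Let $\eta_n=\min(u_n\setminus\gamma)$. This exists because $f_\alpha(i)\in u_n$, and we have $\eta_n>\gamma$.

The set $C^i_{\eta_n}$ meets $[\gamma,\eta_n)$, whereas $u_n$ does not. Since $u_n$ is full, it follows that $\eta_n\in S^i$. By (3), $\eta_n\notin E^{\nu_n}_i$. As $E^{\nu_n}_i$ is closed and contains $\gamma$,
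$$\gamma\le\sup(E^{\nu_n}_i\cap\eta_n)<\eta_n .$$
This supremum belongs to $u_{n+1}$. Therefore $\eta_{n+1}<\eta_n$ for every $n$, a contradiction. ∎

## 5. Proof of Theorem 2

By Lemma 7, the linear order $\prod_i\theta_i/D$ has cofinality at least $\lambda^+$. We choose a family $\mathcal W$ of at most $\lambda^+$ slaloms according to the following two cases.

**Case 1: $\operatorname{cf}(\prod_i\theta_i/D)=\lambda^+$.** Let $\{e_\beta:\beta<\lambda^+\}$ be cofinal in $\prod_i\theta_i/D$. Let $\mathcal W$ consist of the slaloms
$$i\mapsto g^i_{f_\alpha(i)+1}[e_\beta(i)]\qquad(\alpha,\beta<\lambda^+).$$
Then
$$\text{for every }\varepsilon\in\textstyle\prod_i\mu_i\text{ there is }w\in\mathcal W\text{ with }\varepsilon(i)\in w(i)\text{ for almost all }i. \tag{5}$$
To see this, choose $\alpha$ with $\varepsilon\le_Df_\alpha$. There is $e\in\prod_i\theta_i$ such that $\varepsilon(i)=g^i_{f_\alpha(i)+1}(e(i))$ for almost all $i$. Now choose $\beta$ with $e<_De_\beta$.

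**Case 2: $\operatorname{cf}(\prod_i\theta_i/D)>\lambda^+$.** Let $\mathcal W$ be given by Lemma 8.

In either case, enumerate $\mathcal W=\{w_\alpha:\alpha<\lambda^+\}$, allowing repetitions. By recursion on $\alpha<\lambda^+$, choose a slalom $a_\alpha$, then $k_\alpha\in\prod_i\theta_i$, and then $\xi_\alpha\in\prod_i\mu_i$, so that the following hold.

- **(A)** If $\beta<\alpha$, then for almost all $i$,
 $$w_\beta(i)\cup a_\beta(i)^*\subseteq a_\alpha(i)\qquad\text{and}\qquad k_\beta(i)<k_\alpha(i).$$
- **(B)** For every $i$, the ordinal $k_\alpha(i)$ separates $a_\alpha(i)$, and $a_\alpha(i)\cup\{f_\alpha(i)\}\subseteq\xi_\alpha(i)$.

Lemma 7 gives (A). We obtain (B) by increasing $k_\alpha(i)$ if necessary and taking $\xi_\alpha(i)$ large enough.

Given a map $v:\lambda^+\to V^i$ and a graph $G$ on $V^i$, the *pullback* of $G$ along $v$ joins $\alpha$ and $\beta$ when $v(\alpha)$ and $v(\beta)$ are adjacent in $G$. A pullback of a triangle-free graph is triangle-free.

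### The graphs in Case 1

For $j\le i<\kappa$, define $v^{j,i}:\lambda^+\to V^i$ by
$$v^{j,i}(\alpha)=\big(k_\alpha(j),\ k_\alpha(i),\ a_\alpha(i),\ \xi_\alpha(i)\big).$$
Take the pullbacks of $G(P^i)$ along these maps. They form a family of at most $\kappa$ triangle-free graphs on $\lambda^+$. Suppose that $A,B\in[\lambda^+]^{\lambda^+}$ and that none of these graphs has an edge between $A$ and $B$.

We first find $j<\kappa$ and distinct $s,t<\theta_j$ such that both
$$A'=\{\alpha\in A:k_\alpha(j)=s\}\qquad\text{and}\qquad B'=\{\beta\in B:k_\beta(j)=t\}$$
have size $\lambda^+$. There are only $\lambda$ pairs $(j,s)$. So for all but at most $\lambda$ many $\alpha\in A$, every set $\{\alpha'\in A:k_{\alpha'}(j)=k_\alpha(j)\}$, for $j<\kappa$, has size $\lambda^+$. The same holds for $B$. Take distinct $\alpha\in A$ and $\beta\in B$ with this property. By (A), there is $j$ with $k_\alpha(j)\ne k_\beta(j)$. Let $s=k_\alpha(j)$ and $t=k_\beta(j)$.

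For $i\ge j$, put $X_i=v^{j,i}[A']$ and $Y_i=v^{j,i}[B']$. Every $x\in X_i$ has $t_x=s$, and every $y\in Y_i$ has $t_y=t$. The graph $G(P^i)$ has no edge between $X_i$ and $Y_i$. Since $S^i_{p^i(s,t)}$ is stationary, Lemma 5 yields $\varepsilon(i)\in S^i_{p^i(s,t)}$ such that $X_i\times Y_i$ contains no $\varepsilon(i)$-pair. Put $\varepsilon(i)=0$ for $i<j$.

By (5) and (A), every sufficiently large $\beta\in B'$ satisfies $\varepsilon(i)\in a_\beta(i)$ for almost all $i$. Fix such a $\beta$, and take $\alpha\in A'$ above $\beta$. By (A),
$$\big(v^{j,i}(\alpha),v^{j,i}(\beta)\big)\in X_i\times Y_i$$
is an $\varepsilon(i)$-pair for almost all $i$. This is a contradiction.

### The graphs in Case 2

By the case assumption, there is $k\in\prod_i\theta_i$ with $k_\alpha<_Dk$ for all $\alpha<\lambda^+$. For $i<\kappa$, define $v^i:\lambda^+\to V^i$ by
$$v^i(\alpha)=\big(k_\alpha(i),\ \max\{k_\alpha(i),k(i)\},\ a_\alpha(i),\ \xi_\alpha(i)\big).$$
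Take the pullbacks of $G(Q^i_{l,m})$ along $v^i$, for $i<\kappa$ and $l,m<\omega$. Again there are at most $\kappa$ graphs, all triangle-free. Suppose that $A,B\in[\lambda^+]^{\lambda^+}$ and that none of these graphs has an edge between $A$ and $B$.

Put $X_i=v^i[A]$ and $Y_i=v^i[B]$. By Lemma 6, for each $i$ there is a club $E_i\subseteq\mu_i$ with the following property.

> **(†)** If $\varepsilon\in E_i\cap S^i$ and $(x,y)\in X_i\times Y_i$ is an $\varepsilon$-pair with $k_x=k_y$, then $E_i\cap(\varepsilon,\xi_x)=\varnothing$.

By the choice of $\mathcal W$ and (A), there are $\beta\in B$ and $\varepsilon\in\prod_i\mu_i$ such that
$$\varepsilon(i)\in a_\beta(i)\cap E_i\cap S^i\quad\text{for almost all }i.$$
Choose $\alpha\in A$ above $\beta$, so large that
$$f_\alpha(i)>\min\big(E_i\setminus(\varepsilon(i)+1)\big)\quad\text{for almost all }i.$$

For almost all $i$, the vertices $x=v^i(\alpha)$ and $y=v^i(\beta)$ satisfy all of the following:

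- $t_y=k_\beta(i)<k_\alpha(i)=t_x$;
- $k_x=k_y=k(i)$;
- $\varepsilon(i)\in a_y\cap E_i\cap S^i$ and $a_y^*\subseteq a_x$;
- $E_i\cap(\varepsilon(i),\xi_x)\ne\varnothing$.

This contradicts (†), and completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 1

For a set $\mathfrak a$ of regular cardinals, $\operatorname{pcf}(\mathfrak a)$ is the set of cofinalities of ultraproducts of $\mathfrak a$. We use three standard theorems of Shelah [Sh]; see also [AM, Sections 2–4].

- **(F1)** If $\nu$ is singular, there is a cofinal set $\mathfrak c\subseteq\nu$ of regular cardinals, of order type $\operatorname{cf}\nu$, such that $\prod\mathfrak c$ has an increasing cofinal sequence of length $\nu^+$ modulo the bounded sets. If $\operatorname{cf}\nu>\omega$, one can take $\mathfrak c=\{\sigma^+:\sigma\in C\}$ for a club $C\subseteq\nu$ of cardinals.
- **(F2)** If $\mathfrak c\subseteq\operatorname{pcf}(\mathfrak a)$ and $|\mathfrak a|,|\mathfrak c|<\min\mathfrak a$, then $\operatorname{pcf}(\mathfrak c)\subseteq\operatorname{pcf}(\mathfrak a)$.
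- **(F3)** If $|\mathfrak a|<\min\mathfrak a$ and $\chi\in\operatorname{pcf}(\mathfrak a)$, there is $\mathfrak b\subseteq\mathfrak a$ with $\max\operatorname{pcf}(\mathfrak b)=\chi$ that belongs to every ultrafilter $U$ on $\mathfrak a$ with $\operatorname{cf}(\prod\mathfrak a/U)=\chi$.

For $\lambda=\aleph_\omega$, (F1) already gives the hypothesis of Theorem 2, since each $\aleph_{n+1}$ is the successor of a regular cardinal.

In general, put $\kappa=\operatorname{cf}\lambda$, and let $D$ be any ultrafilter on $\kappa$ containing no bounded set.

**Suppose that $\operatorname{pp}(\lambda)=\lambda^+$.** Take any increasing sequence $\langle\theta_i:i<\kappa\rangle$ of regular cardinals above $\kappa$ with supremum $\lambda$. The cofinality of $\prod_i\theta_i^+/D$ is at least $\lambda^+$ by Lemma 7, and at most $\operatorname{pp}(\lambda)$. So Theorem 2 applies.

**Suppose that $\lambda=\aleph_\delta$ with $\delta<\lambda$.** There are only $|\delta|$ cardinals below $\lambda$. In particular, no cardinal in $(|\delta|,\lambda)$ is weakly inaccessible. For each regular $\rho\in(|\delta|,\lambda)$, put
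$$\mathfrak a_\rho=\{\theta^+:\rho\le\theta<\lambda,\ \theta\text{ regular}\}.$$

We show by induction that every regular $\chi$ with $\rho<\chi\le\lambda^+$ belongs to $\operatorname{pcf}(\mathfrak a_\rho)$. Such a $\chi$ is a successor, say $\chi=\nu^+$. If $\nu$ is regular, then $\chi\in\mathfrak a_\rho$. If $\nu$ is singular, then $\nu>\rho$, and (F1) gives a set $\mathfrak c\subseteq(\rho,\nu)$ of regular cardinals with $\chi\in\operatorname{pcf}(\mathfrak c)$. By the induction hypothesis, $\mathfrak c\subseteq\operatorname{pcf}(\mathfrak a_\rho)$. So $\chi\in\operatorname{pcf}(\mathfrak a_\rho)$ by (F2).

Thus $\lambda^+\in\operatorname{pcf}(\mathfrak a_\rho)$ for every such $\rho$. Apply (F3) to $\mathfrak a=\mathfrak a_{|\delta|^+}$ and $\chi=\lambda^+$, obtaining $\mathfrak b$. Each $\mathfrak a_\rho$ belongs to an ultrafilter on $\mathfrak a$ whose ultraproduct has cofinality $\lambda^+$. Hence $\mathfrak b$ meets every $\mathfrak a_\rho$, and so is unbounded in $\lambda$.

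Choose an increasing sequence $\langle\theta_i^+:i<\kappa\rangle$ in $\mathfrak b$ with supremum $\lambda$. Each $\theta_i$ is regular and greater than $\kappa$. The cofinality of $\prod_i\theta_i^+/D$ is at most $\max\operatorname{pcf}(\mathfrak b)=\lambda^+$, and at least $\lambda^+$ by Lemma 7. So Theorem 2 applies. ∎

## 7. Consequences and remaining questions

**Corollary 9.** *If $(\ast_\lambda)$ fails for some singular $\lambda$, then the least such $\lambda$ satisfies*
$$\lambda=\aleph_\lambda,\qquad\operatorname{pp}(\lambda)>\lambda^+,\qquad\operatorname{cf}\lambda=\omega .$$

*Proof.* The first two conclusions follow from Theorem 1. For the third we use the lifting idea of [GHS, Theorem 2.1].

Suppose that $\kappa=\operatorname{cf}\lambda>\omega$. By (F1), there are a club $C\subseteq\lambda$ of order type $\kappa$ and a sequence $\langle f_\alpha:\alpha<\lambda^+\rangle$ that is increasing and cofinal in $\prod_{\nu\in C}\nu^+$ modulo the bounded sets. Passing to the limit points of $C$ above $\kappa$, we may assume that each $\nu\in C$ is singular of cofinality less than $\kappa$.

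By the minimality of $\lambda$, for each $\nu\in C$ there is a family of at most $\kappa$ triangle-free graphs on $\nu^+$ with no common independent set of size $\nu^+$. Pull these graphs back along $\alpha\mapsto f_\alpha(\nu)$. Altogether this gives at most $\kappa$ triangle-free graphs on $\lambda^+$.

If $A\in[\lambda^+]^{\lambda^+}$, then $\{f_\alpha:\alpha\in A\}$ is cofinal. So $\{f_\alpha(\nu):\alpha\in A\}$ is unbounded in $\nu^+$ for some $\nu\in C$, and $A$ contains an edge of one of the pullbacks. Thus $(\ast_\lambda)$ holds, a contradiction. ∎

The first two parts of [GHS, Question 3.9] ask for the consistency strength of $(\ast_\lambda)$ together with $2^\lambda>\lambda^+$ at a strong limit singular $\lambda$, in general and for $\lambda=\aleph_\omega$. By Gitik [G1, G2], the failure of SCH, in general or at a strong limit $\aleph_\omega$, is equiconsistent with a measurable $\kappa$ of Mitchell order $\kappa^{++}$. By Theorem 1, $(\ast_{\aleph_\omega})$ holds in every model of ZFC. So the answer to both parts is exactly $o(\kappa)=\kappa^{++}$.

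We do not decide whether $(\ast_\lambda)$ can fail at a fixed point $\lambda=\aleph_\lambda$ with $\operatorname{pp}(\lambda)>\lambda^+$. Nor do we settle the variant in [EHMR, Problem 20.1], in which the set of vertices has size $\aleph_\omega^{\aleph_0}$ rather than $\aleph_{\omega+1}$.
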